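\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Sobolev norms for Coulomb Hartree equations]{Subpolynomial growth of high Sobolev norms for the Hartree and Hartree--Fock equations with Coulomb interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Hartree equation on $\R^3$ with the attractive or the repulsive Coulomb potential. For every $s>1$ and every initial datum in $H^s$, we show that the $H^s$ norm of the solution grows at most like $\exp(C\sqrt{\log t})$, hence more slowly than any power of $t$. No smallness, symmetry or spatial decay is assumed. The same bound holds for mixed states and for the Hartree--Fock equation. The attractive equation has solitons of arbitrarily small mass at every frequency, so its high frequencies need not disperse. We get around this by a frequency decomposition which is read off from a convex envelope and moves with the solution.
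\end{abstract}

\maketitle

\section{Introduction.}

\subsection{The problem and the main results:}

Let $s>1$. We consider the initial value problem
\begin{equation}\label{eq:H}
\begin{cases}
iu_t+\Delta u=\pm\big(|x|^{-1}*|u|^2\big)u,\quad x\in\R^3,\ t\in\R,\\
u|_{t=0}=u_0\in H^s(\R^3).
\end{cases}
\end{equation}
With the plus sign, \eqref{eq:H} is the mean-field equation for charged bosons. With the minus sign it describes self-gravitating bosons, and it is also called the Schr\"odinger--Newton or Choquard equation. For both signs, all solutions are global and bounded in $H^1$. The conservation laws do not control the higher norms.

\begin{theorem}[Bound for the Hartree equation]\label{thm1}
Let $s>1$, and let $u$ be the global solution of \eqref{eq:H}, with either sign. There exists $C=C(s,\|u_0\|_{H^1})$ such that for all $t\in\R$:
\begin{equation}\label{eq:main}
\|u(t)\|_{H^s}\le C\|u_0\|_{H^s}+C\exp\big(C\sqrt{\log(2+|t|)}\big).
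\end{equation}
In particular, $\|u(t)\|_{H^s}=O(|t|^\epsilon)$ as $|t|\to\infty$, for every $\epsilon>0$.
\end{theorem}

We prove this for a more general system. Let $d\ge3$ and $\nu\in\{0,1\}$, and let $u=(u_k)_{k\ge1}$ take values in $\ell^2$. Consider
\begin{equation}\label{eq:HF}
\begin{cases}
i\partial_tu_k+\Delta u_k=\big(w*\sum_l|u_l|^2\big)u_k-\nu\sum_l\big(w*(u_k\bar u_l)\big)u_l,\\
u|_{t=0}=u_0\in H^s(\R^d;\ell^2).
\end{cases}
\end{equation}
The potential is assumed to satisfy:
\begin{enumerate}
\item[(i)] $w\in C^1(\R^d\setminus\{0\})$ is real and even;
\item[(ii)] $|w(x)|+|x||\nabla w(x)|\le C_w|x|^{-1}$.
\end{enumerate}
There is no condition on its sign. For $\nu=0$, \eqref{eq:HF} is the Hartree equation for mixed states. For $\nu=1$, it is the Hartree--Fock equation.

\begin{theorem}[Bound for mixed states and for Hartree--Fock]\label{thm2}
Let $s>1$, and let $u$ be the global solution of \eqref{eq:HF}. There exists $C=C(d,C_w,s,\|u_0\|_{H^1})$ such that, with $N(t):=C\exp(C\sqrt{\log(2+|t|)})$, one has for all $t\in\R$:
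\begin{equation}\label{eq:main2}
\big\|\mathbf 1_{\{|\nabla|\ge N(t)\}}u(t)\big\|_{H^s}\le C\big(1+\|u_0\|_{H^s}\big).
\end{equation}
Consequently, \eqref{eq:main} holds for \eqref{eq:HF}.
\end{theorem}

Theorem \ref{thm1} is the case $d=3$, $\nu=0$, with a single nonzero component.

\begin{remark}
The density matrix $\varrho=\sum_k|u_k\rangle\langle u_k|$ satisfies $\operatorname{Tr}(1-\Delta)^s\varrho=\|u\|_{H^s}^2$. Thus Theorem \ref{thm2} bounds its momentum moments independently of the rank. We do not claim that the rate in \eqref{eq:main} is optimal, and we do not know whether the norms are bounded.
\end{remark}

\subsection{Motivation and earlier results:}

A solution which is bounded in $H^1$ can become large in $H^s$ only by sending part of its energy to high frequencies. Bounds such as \eqref{eq:main} limit the speed of this cascade.

Polynomial bounds for nonlinear dispersive equations go back to Bourgain \cite{B1} and Staffilani \cite{St}. For Hartree equations with a nonnegative integrable potential, Sohinger obtained the rates $t^{s/3+}$ on $\R$ \cite{So1} and $t^{4s/7+}$ on $\R^2$ \cite{So2}. For the same class of potentials on $\R^3$, the recent work of Kapetanios, Rodrigo and Sohinger \cite{KRS} gives $t^{s+}$ when $s>3/2$. For \eqref{eq:H}, a polynomial bound follows from a commutator estimate such as Lemma \ref{lem:high} below. We are not aware of an earlier subpolynomial bound for general $H^s$ data, for either sign.

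For linear equations on tori with smooth time-dependent potentials, Bourgain proved the bound $t^\epsilon$ \cite{B2}. The problem of obtaining such bounds for nonlinear equations is raised in \cite{B3,So2}. They can fail: Chen \cite{Ch} has recently disproved Bourgain's subpolynomial growth conjecture for the defocusing cubic equation on $\mathbb T^2$.

On Euclidean space, the usual route to such bounds is scattering or modified scattering. This is available for small data in weighted spaces; see \cite{HN}, and \cite{KLYY} for Hartree--Fock. It is not available for general solutions of the attractive equation. If $Q$ is the ground state \cite{Li}, then $e^{i\lambda^2t}\lambda^2Q(\lambda x)$ is a soliton with mass $\sim\lambda$ and frequency width $\sim\lambda$. A Galilean boost moves it to any frequency. Hence no global Strichartz bound holds for the high-frequency part of a solution, however small that part is. In addition, the solitons attract each other at long range \cite{KMR}.

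The closest work in method is that of Ifrim and Tataru on small solutions of one-dimensional cubic equations. They derive bilinear $L^2$ bounds from frequency-localized interaction Morawetz identities. These bounds are global in the defocusing case \cite{IT1}. In the focusing case, where small solitons occur, they are proved on time intervals of length $\epsilon^{-6}$ for data of size $\epsilon$ \cite{IT2}. We need bounds for large data which lose only a power of $\log T$ on $[0,T]$.

\subsection{Main ideas of the proof:}

As in \cite{B2,So1}, we estimate the part of the solution above a frequency threshold which depends on the length $T$ of the time interval. As in \cite{So1}, the gain comes from bilinear estimates for separated frequencies. We treat one coordinate $y$ at a time. Since $|w(x)|\lesssim|y|^{-1}$, which is integrable up to a logarithm, the problem becomes one-dimensional with values in a Hilbert space.

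The bilinear estimates come from an interaction Morawetz identity, in the spirit of \cite{CKSTT,CGT,PV,IT1}. Fixed frequency cutoffs cannot be used in it. A small soliton in the transition region of a cutoff would produce an error whose absolute value is not integrable in time.

We therefore adapt the cutoffs to the distribution $\mu_t$ of the frequency in the direction $y$. Given a large number $\Lambda$, we take the convex envelope of
$$a\mapsto \frac{a^2}2-\Lambda\int(\xi-a)_+\,d\mu_t(\xi).$$
We call its contact points \emph{barriers}. Around a barrier, $\mu_t$ has density $O(1/\Lambda)$ at every scale. Interactions which take place between two consecutive barriers conserve mass and momentum, so they do not move the envelope. Our cutoffs are built from the slope of the envelope and vary only near barriers. The device is reminiscent of Graf's cluster function in $N$-body scattering \cite{Gr}, and of the convex hull formula for sticky particles \cite{BG}.

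Let $\cB_\Lambda$ be the total size, over $[0,T]$, of the bilinear interactions near barriers. We show that both the nonlinear errors and the motion of the cutoffs are controlled by the same quantity at a lower level:
$$\cB_{10^4\Lambda}\lesssim(\log T)^C\big(1+\Lambda^{-1}\cB_\Lambda\big).$$
We start from $\Lambda=\exp(C\sqrt{\log T})$ and iterate about $\sqrt{\log T}$ times. This improves the trivial bound $T(\log T)^C$ to $(\log T)^C$. A version of the inequality restricted to high frequencies then gives Theorem \ref{thm2}.

\medskip
\textbf{Organization of the paper:}
Section 2 sets up the notation and decomposes the nonlinearity. In Section 3, we define the barriers and deduce Theorem \ref{thm2} from an iteration bound. Section 4 contains the proof of the iteration bound. Three auxiliary lemmas are proved in Appendices A, B and C.

\section{Notation and basic estimates.}

Constants may depend on $d$, $C_w$, $s$ and $\|u_0\|_{H^1}$, but on nothing else. We fix a large time $T$. Let $Z$ be the least power of $2$ with $Z\ge T^{4s+2}$, and put
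$$\delta:=Z^{-1},\qquad L:=\log Z.$$
We write $A\lesssim B$ for $A\le CB$, and $A\lessapprox B$ for $A\le CL^CB$. A dot denotes a time derivative. Inner products are linear in the first argument. For an interval $I$, we denote by $\lambda I$ the concentric interval which is $\lambda$ times as long. We fix a smooth even function $\chi$ with $0\le\chi\le1$, equal to $1$ on $[-100,100]$ and supported in $[-101,101]$.

Write $x=(y,z)\in\R\times\R^{d-1}$. We view functions of $x$ as functions of $y$ with values in $\cH:=L^2(\R^{d-1};\ell^2)$, and $|f(y)|$ is the norm in $\cH$. We put $D:=-i\partial_y$. The unitary Fourier transform in $y$ is $\hat f(\xi)$, and its support is the \emph{spectrum} of $f$. The Fourier transform in all variables is $\mathcal Ff(\zeta)$.

\subsection{A majorant for multipliers:}
Let
$$\kappa(y):=\frac1{(\delta+|y|)(1+\delta|y|)},\qquad f^\sharp:=\big(\kappa*|f|^2\big)^{1/2}.$$
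We have $\int\kappa\lesssim L$. Since $\kappa$ decreases in $|y|$ and $\kappa(y/2)\le4\kappa(y)$, we also have $\kappa*\kappa\lesssim L\kappa$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:sharp}
\kappa*|f|+\kappa*f^\sharp\lessapprox f^\sharp,\qquad \kappa*(f^\sharp)^2\lessapprox(f^\sharp)^2,\qquad\|f^\sharp\|_2\lessapprox\|f\|_2.
\end{equation}
If the spectrum of $f$ lies in an interval of length $O(r)$, Bernstein's inequality gives
\begin{equation}\label{eq:bern}
\|f^\sharp\|_\infty^2\lessapprox r\|f\|_2^2.
\end{equation}

We call a multiplier $m$ \emph{admissible} if $\delta\|m\|_1+\|m'\|_1+\delta\operatorname{Var}(m')\lesssim1$. Its kernel is then $O(\min\{Z,|y|^{-1},Zy^{-2}\})=O(\kappa)$. Hence
\begin{equation}\label{eq:adm}
|m(D)f|\lesssim\kappa*|f|,\qquad |m(D)f|+(m(D)f)^\sharp\lessapprox f^\sharp.
\end{equation}

\subsection{Blocks and pairs:}
A \emph{scale} is one of the $O(L)$ numbers $\delta,2\delta,4\delta,\dots,Z/2$. A \emph{block} of scale $r$ is an interval $I=[c_I-r,c_I+r]$ with $c_I\in r\Z$. Choose a smooth $\psi\ge0$, supported in $[-1,1]$, with $\sum_{n\in\Z}\psi(\cdot-n)=1$. We set $P_I:=\psi((D-c_I)/r)$ and $f_I:=P_If$.

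Suppose that $\ell$ is a Lipschitz function with $|\ell'|\lesssim1$, and that $\ell'$ has variation $O(1)$ on every interval of length $\delta$. If $I$ has scale $r$ and $|c-c_I|\lesssim r$, then
\begin{equation}\label{eq:lip}
(\ell(D)-\ell(c))P_I=r\,m(D)P_I\quad\text{with $m$ admissible.}
\end{equation}
Indeed, one can take $m(\xi)=r^{-1}(\ell(\xi)-\ell(c))\chi((\xi-c_I)/r)$.

A \emph{pair} $p=\{I,J\}$ consists of two blocks of the same scale $r=r_p$ with $90r\le c_J-c_I\le210r$. We put
$$p^*:=500I,\qquad |p|:=\max\{|c_I|,|c_J|\}.$$
A block of $p$ at which the maximum is attained is called \emph{outer}. Since $|p|\ge45r$,
\begin{equation}\label{eq:height}
|p|\ge|\xi|/13\quad\text{for all }\xi\in p^*.
\end{equation}

\subsection{Decomposition of the nonlinearity:}
For $f,g\in\ell^2$, let $S(f,g)$ be the operator $k\mapsto\langle f,g\rangle k-\nu\langle k,g\rangle f$ on $\ell^2$. For functions $f,g$, let $V(f,g):=w*S(f,g)$. Then \eqref{eq:HF} reads
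$$iu_t+\Delta u=Vu,\qquad V:=V(u,u),$$
and $V$ is self-adjoint at each point. Hardy's inequality gives
\begin{equation}\label{eq:hardy}
\|V(f,g)\|_\infty+\|V(g,f)\|_\infty\lesssim\|f\|_2\|\nabla g\|_2,\qquad
\|\nabla V(f,g)\|_\infty\lesssim\|\nabla f\|_2\|\nabla g\|_2.
\end{equation}

Let $w_0:=w\mathbf 1_{\{\delta\le|x|\le Z\}}$ and $\cN(f_2,f_3,f_4):=(w_0*S(f_3,f_4))f_2$. If $\xi_k$ is the frequency of $f_k$ and $\xi_1$ is the output frequency, then
\begin{equation}\label{eq:mom}
\xi_1-\xi_2=\xi_3-\xi_4.
\end{equation}
Let $\cN^r$ be the operator obtained by inserting in $\cN$ the symbol
$$\sigma_r:=\chi\Big(\frac{\xi_3-\xi_4}r\Big)\chi\Big(\frac{\xi_2-\xi_4}r\Big).$$
For each scale $r$, we define
$$\cN_r:=\cN^{2r}-\cN^r,\qquad Q_r(f_1,f_2,f_3,f_4):=\langle\cN_r(f_2,f_3,f_4),f_1\rangle_{L^2}.$$

\begin{lemma}\label{lem:dec}
For each scale $r$, one has:
\begin{gather}
|\cN_r(f_2,f_3,f_4)|\lessapprox f_2^\sharp f_3^\sharp f_4^\sharp,\label{eq:point}\\
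Q_r(f_1,f_2,f_3,f_4)=Q_r(f_4,f_3,f_2,f_1)=\overline{Q_r(f_2,f_1,f_4,f_3)}.\label{eq:sym}
\end{gather}
If $\|u\|_{H^1}+\|f\|_{H^1}\lesssim1$, then
\begin{equation}\label{eq:rem}
\Big\|V(u,u)f-\sum_r\cN_r(f,u,u)\Big\|_2\lessapprox\delta.
\end{equation}
\end{lemma}

Lemma \ref{lem:dec} is proved in Appendix A.

A \emph{quartet} of scale $r$ is a quadruple $q=(I_1,I_2,I_3,I_4)$ of blocks of scale $r$ which contain points $\xi_k\in I_k$ satisfying \eqref{eq:mom} and
$$100r\le\max\{|\xi_3-\xi_4|,|\xi_2-\xi_4|\}\le202r.$$
By the support of $\sigma_{2r}-\sigma_r$,
$$\cN_r(f_2,f_3,f_4)=\sum_qP_{I_1}\cN_r(P_{I_2}f_2,P_{I_3}f_3,P_{I_4}f_4).$$
By \eqref{eq:mom}, \emph{every quartet splits into two pairs}: either $\{I_1,I_2\}$ and $\{I_3,I_4\}$, or $\{I_1,I_3\}$ and $\{I_2,I_4\}$. In both pairs the distance of the centers is between $98r$ and $204r$. Thus they remain pairs if $I_1$ is replaced by a block $I_1'$ of scale $r$ with $|c_{I_1'}-c_{I_1}|\le2r$.

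Let $H_q$ be the convex hull of the four blocks. Their centers are within $406r$ of each other. So, for each of the pairs $p$ just described, $p^*$ contains the $\delta$-neighborhood of $H_q$. Each pair arises from $O(1)$ quartets.

\section{The Hartree and Hartree--Fock equations.}

\subsection{Basic facts about the equation and definition of the barriers:}

By \eqref{eq:hardy}, the nonlinearity is locally Lipschitz on $H^1$. The quantities
$$\|u\|_2^2\quad\text{\emph{(Mass)}},\qquad\tfrac12\|\nabla u\|_2^2+\tfrac14\langle Vu,u\rangle\quad\text{\emph{(Energy)}}$$
are conserved, and $|\langle Vu,u\rangle|\lesssim\|u\|_2^3\|\nabla u\|_2$. Hence \eqref{eq:HF} has a unique solution $u\in C(\R;H^1)$, and $\sup_t\|u(t)\|_{H^1}\lesssim1$. This argument is classical \cite{BDF,CG,GV}. All our computations are valid at this regularity.

We will estimate the tails
$$M(N):=\sup_{0\le t\le T}\int_{|\zeta|\ge N}|\mathcal Fu(t,\zeta)|^2\,d\zeta.$$
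For very large $N$, the following elementary bound suffices. It is proved in Appendix C.

\begin{lemma}\label{lem:high}
For $N\ge1$, one has $M(N)\lesssim\int_{|\zeta|\ge N/2}|\mathcal Fu_0|^2d\zeta+T^2N^{-2}M(N/8)$.
\end{lemma}

Let $d\mu_t:=|\hat u(t,\xi)|^2d\xi$. If $\Psi$ is a real Lipschitz function, independent of time, then
$$\frac d{dt}\int\Psi\,d\mu_t=\mathfrak F_t(\Psi):=2\im\langle Vu,\Psi(D)u\rangle.$$
This follows by differentiating $e^{-it\Delta}u$, which belongs to $C^1(\R;H^1)$. Note that $\mathfrak F_t(1)=0$. We often omit $t$ from the notation.

Fix a \emph{level} $\Lambda\ge1$, and put
$$h_t(a):=\int(\xi-a)_+\,d\mu_t(\xi),\qquad\varphi_t(a):=\frac{a^2}2-\Lambda h_t(a).$$
Let $g_t$ be the largest convex function on $\R$ such that $g_t\le\varphi_t$ on the lattice $\delta\Z$. A \emph{barrier} is a point $a\in\delta\Z$ with $g_t(a)=\varphi_t(a)$. A \emph{gap} is the closed interval between two consecutive barriers. Since $\varphi_t$ grows quadratically, the gaps cover $\R$, and $g_t$ is affine on each of them. We define
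$$\gamma:=\partial_\xi g,\qquad\Gamma(\xi):=\frac1\delta\int_{\xi-\delta/2}^{\xi+\delta/2}\gamma,\qquad\theta(\xi):=\xi-\Gamma(\xi).$$

\begin{lemma}[Properties of the barriers]\label{lem:bar}
There is a constant $C_0\ge1024$ such that the following statements hold at every level $\Lambda\ge1$.
\begin{enumerate}
\item[(i)] If $a$ is a barrier and $R\ge\delta$, then $\mu([a-R,a+R])\lesssim R/\Lambda$.
\item[(ii)] Every gap has length at most $C_0\Lambda/4$.
\item[(iii)] For $a\in\delta\Z$, the derivative $\Gamma'$ is constant on $(a-\frac\delta2,a+\frac\delta2)$. Its value lies in $[0,1]$, and it is $0$ unless $a$ is a barrier. In particular, $\Gamma$ and $\theta$ are nondecreasing.
\item[(iv)] If $a$ is a barrier of level $10^4\Lambda$ and $R\in\delta\mathbb N$, then the function $\theta$ of level $\Lambda$ satisfies $\theta(a+R)-\theta(a-R)\le4\cdot10^{-4}R$.
\item[(v)] The function $g_t(\xi)$ is Lipschitz in $t$, uniformly in $\xi$. For almost every $t$, the function $\dot g_t$ is affine on each gap, and it equals $-\Lambda\mathfrak F_t((\cdot-a)_+)$ at each barrier $a$.
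\end{enumerate}
\end{lemma}

Lemma \ref{lem:bar} is proved in Appendix B.

We say that a pair $p=\{I,J\}$ is \emph{open} at level $\Lambda$ and time $t$ if $p^*$ contains a barrier. For $N\ge0$, we define
$$\beta(p):=r_p\int(u_I^\sharp)^2(u_J^\sharp)^2\,dy,\qquad
b_\Lambda(t,N):=\sum_{\substack{p\text{ open}\\|p|\ge N}}\beta(p),\qquad
\cB_\Lambda(N):=\int_0^Tb_\Lambda(t,N)\,dt.$$
If $K$ is an outer block of $p$, then \eqref{eq:sharp} and \eqref{eq:bern} give $\beta(p)\lessapprox r_p^2\mu(K)\lesssim\int_K\xi^2d\mu$. Summing over all pairs, we obtain the trivial bound
\begin{equation}\label{eq:trivial}
\cB_\Lambda(0)\lessapprox T.
\end{equation}

\subsection{An iteration bound and proof of Theorem \ref{thm2}:}

The proof rests on two estimates. The constants in both are independent of $\Lambda$.

\begin{proposition}[Flux across the barriers]\label{prop:flux}
Let $N\ge0$. Suppose that $\Psi$ is real, $1$-Lipschitz, affine on $(-N,N)$, and affine on each gap at time $t$. Then
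\begin{equation}\label{eq:flux}
|\mathfrak F_t(\Psi)|\lessapprox b_\Lambda(t,N/13)+\delta.
\end{equation}
If $N=0$ or $N\ge C_0\Lambda/2$, then for almost every $t$:
\begin{equation}\label{eq:motion}
\int_{|\xi|\ge N}|\dot\gamma_t|\,d\xi\lessapprox\Lambda\big(b_\Lambda(t,N/26)+\delta\big).
\end{equation}
\end{proposition}

\begin{proposition}[Iteration bound]\label{prop:iter}
For $\Lambda\ge1$ and $N\ge C_0\Lambda$, one has:
\begin{align}
\cB_{10^4\Lambda}(0)&\lessapprox1+\Lambda^{-1}\cB_\Lambda(0),\label{eq:it1}\\
\cB_{10^4\Lambda}(N)&\lessapprox M(N/2)\big(1+\cB_\Lambda(0)\big)+\Lambda^{-1}\cB_\Lambda(N/52)+T\delta.\label{eq:it2}
\end{align}
\end{proposition}

We first derive the theorem from these estimates.

\begin{proof}[Proof of Theorem \ref{thm2}, assuming Propositions \ref{prop:flux} and \ref{prop:iter}]
Let $n:=\lceil\sqrt L\rceil$ and $\Lambda_j:=10^{4j}e^{2\sqrt L}$. Since $T$ is large, we have $CL^C\Lambda_j^{-1}\le e^{-\sqrt L}$. Also, $e^{-n\sqrt L}\le\delta$. By \eqref{eq:it1},
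$$\cB_{\Lambda_{j+1}}(0)\le CL^C+e^{-\sqrt L}\cB_{\Lambda_j}(0).$$
Together with \eqref{eq:trivial}, this gives
\begin{equation}\label{eq:global}
\cB_{\Lambda_j}(0)\lessapprox1\quad\text{for all }j\ge n.
\end{equation}
Next, let $N\ge52^nC_0\Lambda_{2n}$, and put $Y_k:=\cB_{\Lambda_{n+k}}(52^{k-n}N)$ for $0\le k\le n$. By \eqref{eq:it2} and \eqref{eq:global},
$$Y_0\lessapprox1,\qquad Y_{k+1}\le CL^C\big(M(52^{-n}N)+T\delta\big)+e^{-\sqrt L}Y_k.$$
Therefore
\begin{equation}\label{eq:local}
\cB_{\Lambda_{2n}}(N)\lessapprox M(52^{-n}N)+T\delta.
\end{equation}

We now work at the level $\Lambda=\Lambda_{2n}$. For an integer $R\ge26\cdot52^nC_0\Lambda$, consider
$$H(t):=\Lambda^{-1}\big(R^2/2-g_t(R)\big).$$
Let $[a,b]$ be a gap containing $R$ at time $t$. By Lemma \ref{lem:bar}(ii), $a\ge R/2$. We have $h_t(R)\le H(t)$, because $g_t(R)\le\varphi_t(R)$. On the other hand, $g_t(R)$ is the linear interpolation of $\varphi_t(a)$ and $\varphi_t(b)$. Since the square is convex and $h_t$ is nonincreasing, $H(t)\le h_t(R/2)$. Finally, Lemma \ref{lem:bar}(v) and \eqref{eq:flux} give $|\dot H|\lessapprox b_\Lambda(t,R/26)+\delta$. By \eqref{eq:local}, we deduce that for $0\le t\le T$:
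$$R\,\mu_t([2R,\infty))\le h_t(R)\le h_0(R/2)+CL^C\big(M(52^{-n}R/26)+T\delta\big).$$

The assumptions on $w$ are invariant under reflections and permutations of the coordinates. So the same bound holds for each of the $2d$ directions $\pm\zeta_j$. We take $R=\lfloor N/(2\sqrt d)\rfloor$ and add these bounds. For $N>T^2$, we use Lemma \ref{lem:high} instead. It follows that there is a power of two $X\sim e^{C\sqrt L}$ such that for all $N\ge X^2$:
\begin{equation}\label{eq:tail}
M(N)\lesssim\frac1N\int_{|\zeta|\ge cN}|\zeta||\mathcal Fu_0|^2d\zeta+\frac XNM(N/X)+XT\delta\,\mathbf 1_{\{N\le T^2\}}.
\end{equation}
Here $c=c(d)>0$. Since $T$ is large, $X\le T$.

For a large $N_2$, let $\Sigma:=\sum_{1\le N\le N_2}N^{2s}M(N)$, where $N$ runs over powers of $2$. We multiply \eqref{eq:tail} by $N^{2s}$ and sum, using $T^{4s}XT\delta\le1$. For any $N_1\ge X^2$, we obtain
\begin{equation}\label{eq:sum}
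\sum_{N_1\le N\le N_2}N^{2s}M(N)\le C_1\big(1+\|u_0\|_{H^s}^2\big)+C_1\frac{X^{2s+1}}{N_1}\Sigma,
\end{equation}
with a constant $C_1\ge1$. The choice $N_1=N_0:=2C_1X^{2s+1}$ and conservation of mass give
$$\Sigma\lesssim N_0^{2s}+\|u_0\|_{H^s}^2.$$
We insert this in \eqref{eq:sum} with $N_1=N_0^{2s+1}$, and let $N_2\to\infty$. The result is
$$\sup_{0\le t\le T}\big\|\mathbf 1_{\{|\nabla|\ge2N_0^{2s+1}\}}u(t)\big\|_{H^s}^2\lesssim1+\|u_0\|_{H^s}^2.$$
Since $N_0\le\exp(C\sqrt{\log T})$ and $T$ is any sufficiently large number, \eqref{eq:main2} holds for $t\ge0$. For $t<0$, we apply this to the solution $\overline{u(-t)}$. The remaining frequencies contribute $O(N(t)^s)$ to the $H^s$ norm, which proves \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:flux}]
We may assume that $\Psi(0)=0$, so that $\|\Psi(D)u\|_2\lesssim1$. We write $\Psi u$ for $\Psi(D)u$. By \eqref{eq:rem},
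$$\mathfrak F_t(\Psi)=2\sum_r\im Q_r(\Psi u,u,u,u)+O(L^C\delta).$$
By \eqref{eq:sym}, the quantity $4i\im Q_r(\Psi u,u,u,u)$ equals
$$Q_r(\Psi u,u,u,u)-Q_r(u,\Psi u,u,u)-Q_r(u,u,\Psi u,u)+Q_r(u,u,u,\Psi u).$$
This form carries the symbol $\Psi(\xi_1)-\Psi(\xi_2)-\Psi(\xi_3)+\Psi(\xi_4)$. We decompose it into quartets. By \eqref{eq:mom}, a quartet $q$ contributes nothing if $\Psi$ is affine on $H_q$.

Otherwise, $H_q$ contains a barrier $a$ with $|a|\ge N$. The two pairs $p_1,p_2$ of $q$ are then open, and $|p_1|,|p_2|\ge N/13$ by \eqref{eq:height}. We replace $\Psi$ by $\Psi-\Psi(c_{I_1})$, which does not change the symbol, and we estimate the four terms separately. By \eqref{eq:lip}, \eqref{eq:adm} and \eqref{eq:point}, the contribution of $q$ is
$$\lessapprox r\int u_{I_1}^\sharp u_{I_2}^\sharp u_{I_3}^\sharp u_{I_4}^\sharp\,dy\le\beta(p_1)+\beta(p_2).$$
Summation over $q$ and $r$ gives \eqref{eq:flux}.

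For a gap $G=[a,b]$, let $\Psi_G(\xi):=(\xi-a)_+-(\xi-b)_+$. By Lemma \ref{lem:bar}(v), $\int_G|\dot\gamma|=\Lambda|\mathfrak F_t(\Psi_G)|$. The gaps which meet $\{|\xi|\ge N\}$ lie in $\{|\xi|\ge N/2\}$, by Lemma \ref{lem:bar}(ii). For any finite family of them and any choice of signs, \eqref{eq:flux} applies to $\sum_G\pm\Psi_G$, with $N/2$ in place of $N$. This proves \eqref{eq:motion}.
\end{proof}

\section{Proof of the iteration bound.}

In this section we prove Proposition \ref{prop:iter}. Barriers, gaps and open pairs are those of level $\Lambda$, unless we say otherwise. Until Subsection \ref{sub:sum}, we fix a pair $p=\{I,J\}$ of scale $r$, with $c_I<c_J$. The letter $K$ stands for either block of $p$, and $K'$ for the other one.

\subsection{The moving cutoffs:}

We measure the oscillation of $\theta$ near $p$ by
$$o_p(t):=\frac1{r^2}\int_{300r}^{301r}\big(\theta(c_I+\tau)-\theta(c_I-\tau)\big)\,d\tau,$$
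and we put $\eta_p:=\min\{1,(2-2o_p)_+\}$. Both functions are Lipschitz in time, and
\begin{equation}\label{eq:eta}
|\dot\eta_p|\lesssim\mathbf 1_{\{o_p\le1\}}\,r^{-2}\int_{302I}|\dot\gamma|.
\end{equation}
If $p^*$ contains a barrier of level $10^4\Lambda$, then Lemma \ref{lem:bar}(iv) with $R=801r$ gives $o_p<1/2$. Hence
\begin{equation}\label{eq:on}
\eta_p=1\quad\text{whenever $p$ is open at level }10^4\Lambda.
\end{equation}
Let $\overline\Gamma_K$ be the average of $\Gamma$ over $K$. We define
$$\Phi_K(t,\xi):=\chi\Big(\frac{50(\Gamma(\xi)-\overline\Gamma_K)}r\Big),\qquad v_K:=\Phi_K(t,D)u.$$

Since $\eta_p$ vanishes when $o_p\ge1$, we only need estimates at times when
\begin{equation}\label{eq:small}
o_p\le1.
\end{equation}
We assume this until Subsection \ref{sub:sum}. Then $\theta$ varies by at most $r$ on $300I$, which has two consequences.

First, $|\Gamma(\xi)-\overline\Gamma_K-(\xi-c_K)|\le r$ on $300I$. Since $\Gamma$ is monotone,
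$$\Phi_K=1\text{ on }K,\qquad\operatorname{supp}\Phi_K\subset4K.$$
By Lemma \ref{lem:bar}(iii), $\Phi_K$ is admissible, and \eqref{eq:lip} applies to $\ell=r\Phi_K$.

Second, $\theta'=1$ on a gap $G$, except within $\delta/2$ of its endpoints. So $|G\cap300I|\le2r$, and every gap which meets $5K$ lies in $7K$. In particular, $7K$ contains a barrier. By Lemma \ref{lem:bar}(i),
\begin{equation}\label{eq:light}
\mu(4I)+\mu(4J)\lesssim r/\Lambda.
\end{equation}

\subsection{The interaction functional:}

Let $\mathcal K(y):=\int_0^y\kappa$, and define
\begin{align*}
\cI_p&:=\iint\mathcal K(y'-y)|v_I(y)|^2|v_J(y')|^2\,dy\,dy',\\
\cD_p&:=r\iint\kappa(y'-y)|v_I(y)|^2|v_J(y')|^2\,dy\,dy'=r\int(v_{K'}^\sharp)^2|v_K|^2\,dy.
\end{align*}
Since $u_K=P_Kv_K$, we have $u_K^\sharp\lessapprox v_K^\sharp$. Using $\kappa*\kappa\lesssim L\kappa$ and $|\mathcal K|\lesssim L$, we find
\begin{equation}\label{eq:ID}
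\beta(p)\lessapprox\cD_p,\qquad|\cI_p|\lessapprox\mu(4I)\mu(4J).
\end{equation}

The function $v_K$ satisfies
$$i\partial_tv_K+\Delta v_K=Vv_K+F_K,\qquad F_K:=[\Phi_K(D),V]u+i\dot\Phi_K(D)u.$$
Let $j_K:=\im\langle\partial_yv_K,v_K\rangle_\cH$. Since $V$ is pointwise self-adjoint,
$$\partial_t|v_K|^2+2\partial_yj_K=2\im\langle F_K,v_K\rangle_\cH.$$
As $u\in C(H^1)\cap C^1(H^{-1})$, this identity can be tested against bounded Lipschitz functions of $y$. The cutoffs are Lipschitz in $t$, uniformly in $\xi$. So $\cI_p$ is Lipschitz on $[0,T]$, and almost everywhere
\begin{equation}\label{eq:mor}
\begin{split}
\dot\cI_p={}&2\iint\kappa(y'-y)\big(|v_I(y)|^2j_J(y')-j_I(y)|v_J(y')|^2\big)\,dy\,dy'\\
&+2\sum_{K\in p}\im\langle F_K,W_Kv_K\rangle.
\end{split}
\end{equation}
Here $W_I:=-\mathcal K*|v_J|^2$ and $W_J:=\mathcal K*|v_I|^2$. The spectrum of $W_K$ lies in $[-8r,8r]$, and
\begin{equation}\label{eq:W}
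|W_K'|=(v_{K'}^\sharp)^2,\qquad\|W_K\|_\infty+\|W_K'\|_1\lessapprox\mu(4K').
\end{equation}

The first term in \eqref{eq:mor} is positive. For fixed $y_0$, the function $U(y):=v_J(y+y_0)\otimes\overline{v_I(y)}$, with values in $\cH\otimes\cH$, has spectrum in $[82r,\infty)$. By Plancherel's theorem,
$$\int\big(|v_I(y)|^2j_J(y+y_0)-j_I(y)|v_J(y+y_0)|^2\big)dy=\int\xi|\hat U(\xi)|^2d\xi\ge82r\|U\|_2^2.$$
We integrate against $\kappa(y_0)$ and conclude that the first term in \eqref{eq:mor} is at least $2\cD_p$.

To state the bound for the other terms, let $\mathcal P(K)$ be the set of pairs $p'$, of any scale, such that $(p')^*\cap5K$ contains a barrier. These pairs are open. Put
$$\cE(K):=\sum_{p'\in\mathcal P(K)}\frac{\beta(p')}{\max\{r,r_{p'}\}}+\frac1{r\Lambda}\int_{7K}|\dot\gamma|+\delta.$$

\begin{lemma}\label{lem:err}
At almost every time at which \eqref{eq:small} holds, one has:
$$|\langle F_K,W_Kv_K\rangle|\le\tfrac14\cD_p+CL^C\mu(4K')\cE(K).$$
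\end{lemma}

\begin{proof}
We write $\Phi,W,v$ for $\Phi_K,W_K,v_K$.

\medskip
\textbf{Step 1: The motion of the cutoff.}
Let $G$ be a gap which meets $5K$. We claim that
\begin{equation}\label{eq:gap}
\int_{2G}|\hat u|\,|\widehat{Wv}|\,d\xi\lessapprox\mu(4K')\frac{|G|}\Lambda.
\end{equation}
The endpoints of $G$ are barriers, so $\mu(\lambda G)\lesssim\lambda|G|/\Lambda$ for $\lambda\ge1$. Split $v=v_1+v_2$, with $v_1:=\mathbf 1_{3G}(D)v$. Then
$$\|Wv_1\|_2\lesssim\|W\|_\infty(|G|/\Lambda)^{1/2}.$$
Away from the origin, $\hat W$ is a function bounded by $\|W'\|_1/|\xi|$. Hence, for $\xi\in2G$,
$$|\widehat{Wv_2}(\xi)|\lesssim\|W'\|_1\int_{4K\setminus3G}\frac{|\hat u(\xi')|}{|\xi-\xi'|}\,d\xi'\lesssim L\|W'\|_1\Lambda^{-1/2}.$$
For the last inequality, we split the integral into $O(L)$ dyadic regions $|\xi-\xi'|\sim R$, with $|G|\lesssim R\lesssim r$. By the Cauchy--Schwarz inequality, each region contributes $O(R^{-1}R^{1/2}(R/\Lambda)^{1/2})$. These two bounds and \eqref{eq:W} give
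$$\|\widehat{Wv}\|_{L^2(2G)}\lessapprox\mu(4K')(|G|/\Lambda)^{1/2},$$
and \eqref{eq:gap} follows.

By Lemma \ref{lem:bar}(v), $\dot\gamma$ takes a constant value $\dot\gamma_G$ on each gap. The chain rule gives
$$|\dot\Phi|\lesssim\frac1r\sum_{G\cap5K\ne\emptyset}|\dot\gamma_G|\mathbf 1_{2G}+\frac1{r^2}\Big(\int_{2K}|\dot\gamma|\Big)\mathbf 1_{4K}.$$
For the sum we use \eqref{eq:gap}. For the last term we use
$$\int_{4K}|\hat u||\widehat{Wv}|\le\|W\|_\infty\mu(4K)\lessapprox\mu(4K')\frac r\Lambda.$$
All the gaps in the sum lie in $7K$. Therefore
\begin{equation}\label{eq:step1}
|\langle\dot\Phi(D)u,Wv\rangle|\lessapprox\frac{\mu(4K')}{r\Lambda}\int_{7K}|\dot\gamma|.
\end{equation}

\medskip
\textbf{Step 2: Decomposition of the commutator.}
We apply \eqref{eq:rem} with $f=u$ and with $f=v$. The remainders contribute $\lessapprox\delta\mu(4K')$. Up to these, $[\Phi(D),V]u$ is the sum, over all scales $r'$ and all quartets $q$ of scale $r'$, of
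$$F_q:=\Phi(D)P_{I_1}\cN_{r'}(u_{I_2},u_{I_3},u_{I_4})-P_{I_1}\cN_{r'}(\Phi(D)u_{I_2},u_{I_3},u_{I_4}).$$
If $\Phi$ is constant on $H_q$, then $F_q=0$. We call the other quartets \emph{active}. There are $O(1+r/r')$ active quartets of scale $r'$.

If $q$ is active, Lemma \ref{lem:bar}(iii) shows that some barrier in $5K$ is within $\delta/2$ of $H_q$. Hence the pairs of $q$, including those formed with a shifted block $I_1'$, belong to $\mathcal P(K)$. Moreover, $\mu(I_k)\lesssim r'/\Lambda\le r'$. By \eqref{eq:bern},
\begin{equation}\label{eq:Linf}
\|u_{I_k}^\sharp\|_\infty\lessapprox r',\qquad1\le k\le4.
\end{equation}
When $r'\le r$, we replace $\Phi$ by $\Phi-\Phi(c_{I_1})$, which does not change $F_q$, and we use \eqref{eq:lip}. When $r'>r$, we use that $\Phi$ is admissible. In both cases, \eqref{eq:adm} and \eqref{eq:point} give
\begin{equation}\label{eq:Fq}
|F_q|\lessapprox\min\{1,r'/r\}\;\kappa*\big(u_{I_2}^\sharp u_{I_3}^\sharp u_{I_4}^\sharp\big).
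\end{equation}
For the quartets of scale $r'$, we split the weight as
$$W=W_{\rm lo}+W_{\rm hi},\qquad W_{\rm lo}:=\chi(101D/r')W.$$

\medskip
\textbf{Step 3: The low frequencies of the weight.}
The spectrum of $F_q$ lies in $I_1$, and that of $W_{\rm lo}$ lies in $[-r',r']$. So in $\langle F_q,W_{\rm lo}v\rangle$ we may replace $v$ by the sum of $P_{I_1'}v=\Phi(D)u_{I_1'}$ over the five blocks $I_1'$ of scale $r'$ with $|c_{I_1'}-c_{I_1}|\le2r'$. We have $\|W_{\rm lo}\|_\infty\lesssim\|W\|_\infty$. By \eqref{eq:Fq}, \eqref{eq:adm} and \eqref{eq:sharp},
$$|\langle F_q,W_{\rm lo}v\rangle|\lessapprox\mu(4K')\min\{1,r'/r\}\sum_{I_1'}\int u_{I_1'}^\sharp u_{I_2}^\sharp u_{I_3}^\sharp u_{I_4}^\sharp\,dy.$$
The four blocks form two pairs $p_1,p_2\in\mathcal P(K)$, and the integral is at most $(\beta(p_1)+\beta(p_2))/r'$. Summing over all active quartets, we get
\begin{equation}\label{eq:step3}
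\sum_q|\langle F_q,W_{\rm lo}v\rangle|\lessapprox\mu(4K')\cE(K).
\end{equation}

\medskip
\textbf{Step 4: The high frequencies of the weight.}
We may assume that $r'<16r$, since otherwise $W_{\rm hi}=0$. The function $W_{\rm hi}$ is the convolution of $W'$ with a kernel of size $O((1+r'|y|)^{-2})=O(\kappa(y)/r')$. By \eqref{eq:W} and \eqref{eq:sharp}, $|W_{\rm hi}|\lessapprox(v_{K'}^\sharp)^2/r'$. We estimate one factor $v_{K'}^\sharp$ by \eqref{eq:bern} and obtain
$$\|W_{\rm hi}v\|_2\lessapprox\frac1{r'}\big(r\mu(4K')\big)^{1/2}\Big(\frac{\cD_p}r\Big)^{1/2}=\frac1{r'}\big(\mu(4K')\cD_p\big)^{1/2}.$$
Let $p_q$ be the pair of $q$ which does not contain $I_1$. We use \eqref{eq:Fq}, and we apply \eqref{eq:Linf} to the factor which does not belong to $p_q$. This gives
$$\|F_q\|_2\lessapprox\frac{r'}r\,r'\Big(\frac{\beta(p_q)}{r'}\Big)^{1/2}.$$
Consequently,
$$|\langle F_q,W_{\rm hi}v\rangle|\lessapprox\Big(\frac{r'}r\Big)^{1/2}\Big(\mu(4K')\frac{\beta(p_q)}r\Big)^{1/2}\cD_p^{1/2}.$$
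There are $O(r/r')$ active quartets at each of these $O(L)$ scales. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:step4}
\sum_q|\langle F_q,W_{\rm hi}v\rangle|\lessapprox\big(\mu(4K')\cE(K)\big)^{1/2}\cD_p^{1/2}.
\end{equation}
The lemma follows from \eqref{eq:step1}, \eqref{eq:step3}, \eqref{eq:step4} and Young's inequality.
\end{proof}

\subsection{Summation over the pairs:}\label{sub:sum}

At times when $o_p\le1$, define the error terms
$$e(p,K):=\mu(4K')\cE(K),\qquad e_0(p):=\frac{\mu(4I)\mu(4J)}{r^2}\int_{302I}|\dot\gamma|.$$
At other times, let them be zero. From \eqref{eq:eta}, \eqref{eq:ID}, \eqref{eq:mor} and Lemma \ref{lem:err}, we obtain for almost every $t\in[0,T]$:
\begin{equation}\label{eq:diff}
\eta_p\cD_p\le\frac d{dt}(\eta_p\cI_p)+CL^C\big(e(p,I)+e(p,J)+e_0(p)\big).
\end{equation}

Let $N=0$ or $N\ge C_0\Lambda$, and put $\Omega:=\{|\xi|\ge N/2\}$. We integrate \eqref{eq:diff} over $[0,T]$ and sum over all pairs with $|p|\ge N$. By \eqref{eq:on} and \eqref{eq:ID}, the left-hand side controls $\cB_{10^4\Lambda}(N)$, up to a factor $CL^C$.

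Let $K_p$ be an outer block of $p$. Since $|c_{K_p}|\ge\max\{N,45r_p\}$, we have $7K_p\subset\Omega$. At each scale, the intervals $4K_p$ have bounded overlap. Hence
\begin{equation}\label{eq:outer}
\sum_{|p|\ge N}\mu(4K_p)\lesssim L\,M(N/2).
\end{equation}
By \eqref{eq:ID}, the boundary terms at $t=0$ and $t=T$ therefore add up to $\lessapprox M(N/2)$.

It remains to sum the errors at a fixed time. We call $e(p,K)$ \emph{exterior} if $7K\subset\Omega$, and we call $e_0(p)$ \emph{exterior} if $302I\subset\Omega$.

\medskip
\textbf{Case 1: The exterior terms.}
Consider first the sum over $\mathcal P(K)$ in $\cE(K)$. Every pair $p'$ which occurs is open, and $(p')^*$ meets $\Omega$. So $|p'|\ge N/26$, by \eqref{eq:height}. Fix $p'$ and the scale $r$ of $p$. The intervals $4K'$ for which $p'\in\mathcal P(K)$ have bounded overlap, and they lie within $O(\max\{r,r_{p'}\})$ of any barrier in $(p')^*$. By Lemma \ref{lem:bar}(i), their masses add up to $O(\max\{r,r_{p'}\}/\Lambda)$. These terms thus contribute
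$$\lesssim L\Lambda^{-1}b_\Lambda(t,N/26).$$
For the terms which contain $\dot\gamma$, including $e_0(p)$, we use \eqref{eq:light}, bounded overlap at each scale, and \eqref{eq:motion}. Their sum is
$$\lesssim L\Lambda^{-2}\int_\Omega|\dot\gamma|\lessapprox\Lambda^{-1}\big(b_\Lambda(t,N/52)+\delta\big).$$
The terms $\delta\mu(4K')$ add up to $O(L\delta)$. In total, Case 1 contributes
\begin{equation}\label{eq:case1}
\lessapprox\Lambda^{-1}b_\Lambda(t,N/52)+\delta.
\end{equation}

\medskip
\textbf{Case 2: The other terms.}
These occur only when $N\ge C_0\Lambda$. For such a term, $302I\not\subset\Omega$. Since $302I$ lies within $512r$ of $c_{K_p}$, this forces $r>N/1024\ge1$. If $e(p,K)$ is not exterior, then $K\ne K_p$, and so $K'=K_p$.

Hence every term in this case contains the factor $\mu(4K_p)$. By $r\ge1$, \eqref{eq:light}, and \eqref{eq:motion} with $N=0$, the remaining factor is $\lessapprox b_\Lambda(t,0)+\delta$. By \eqref{eq:outer}, Case 2 contributes
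\begin{equation}\label{eq:case2}
\lessapprox M(N/2)\big(b_\Lambda(t,0)+\delta\big).
\end{equation}

We integrate \eqref{eq:case1} and \eqref{eq:case2} in time, add the boundary terms, and use $M(0)\lesssim1$ and $T\delta\le1$. For $N=0$ this gives \eqref{eq:it1}, and for $N\ge C_0\Lambda$ it gives \eqref{eq:it2}. Proposition \ref{prop:iter} is proved.\qed

\section{Appendix A: Auxiliary results for the nonlinearity.}

\begin{proof}[Proof of Lemma \ref{lem:dec}]
We have $|w_0(y,z)|\lesssim\kappa(y)$. By the Cauchy--Schwarz inequality, first in $z$ and then in $y$,
\begin{equation}\label{eq:N0}
|\cN(f_2,f_3,f_4)|\lesssim|f_2|\;\kappa*(|f_3||f_4|)\le|f_2|f_3^\sharp f_4^\sharp.
\end{equation}
Let $\delta\le r\le Z$, and let $k_r$ be the kernel of $\chi(D/r)$. Then $|k_r|\lesssim\kappa$ and $\|k_r\|_1\lesssim1$. With $\tau_af:=f(\cdot-a)$, we can write
\begin{equation}\label{eq:transl}
\cN^r(f_2,f_3,f_4)=\iint k_r(a)k_r(b)\,\cN(\tau_bf_2,\tau_af_3,\tau_{a+b}f_4)\,da\,db.
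\end{equation}
By \eqref{eq:N0} and the Cauchy--Schwarz inequality in $(a,b)$,
$$|\cN^r(f_2,f_3,f_4)|^2\lesssim\big(\kappa*|f_2|^2\big)\big(\kappa*(f_3^\sharp)^2\big)\big(\kappa*\kappa*(f_4^\sharp)^2\big).$$
By \eqref{eq:sharp}, the bound \eqref{eq:point} holds for $\cN^r$, and hence for $\cN_r$.

The operator $S$ satisfies $S(f,g)^*=S(g,f)$ and $\langle S(f_3,f_4)f_2,f_1\rangle=\langle S(f_2,f_1)f_3,f_4\rangle$. Since $w_0$ is real and even, the form $\langle\cN(f_2,f_3,f_4),f_1\rangle$ has both symmetries in \eqref{eq:sym}. The symbol $\sigma_r$ is real. On the set \eqref{eq:mom}, it is invariant under the corresponding permutations, because $\chi$ is even. This proves \eqref{eq:sym}.

The function in \eqref{eq:rem} equals
$$\big((w-w_0)*S(u,u)\big)f+\cN^\delta(f,u,u)+(\cN-\cN^Z)(f,u,u).$$
Since $|w-w_0|\lesssim\delta(1+|x|^{-2})$, Hardy's inequality shows that the first term is $O(\delta)$ in $L^2$.

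The second term is a sum of terms $\cN^\delta(f_{I_2},u_{I_3},u_{I_4})$ over blocks of scale $\delta$ at mutual distance $O(\delta)$. Each has its spectrum within $O(\delta)$ of $I_2$. By the pointwise bound and \eqref{eq:bern}, each has $L^2$ norm $\lessapprox\delta\|f_{I_2}\|_2$. Almost orthogonality gives the bound $\lessapprox\delta$ for the sum.

For the third term, we split each argument at $|\xi|=Z$. The part in which all three frequencies are at most $Z$ vanishes, since $\sigma_Z=1$ there. In each other part, one argument is $O(\delta)$ in $L^2$. The other two are $O(1)$ in $L^\infty_y\cH$, by the one-dimensional Sobolev inequality. The first inequality in \eqref{eq:N0} and \eqref{eq:transl} again give the bound $\lessapprox\delta$.
\end{proof}

\section{Appendix B: Auxiliary results for the barriers.}

\begin{proof}[Proof of Lemma \ref{lem:bar}]
Write $\Delta_Rf(a):=f(a+R)+f(a-R)-2f(a)$. If $a$ is a barrier and $R\in\delta\mathbb N$, then
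\begin{equation}\label{eq:second}
0\le\Delta_Rg(a)\le\Delta_R\varphi(a)=R^2-\Lambda\int(R-|\xi-a|)_+\,d\mu.
\end{equation}

(i) For $R\in\delta\mathbb N$, \eqref{eq:second} with $2R$ in place of $R$ gives $\mu([a-R,a+R])\le4R/\Lambda$. The general case follows by rounding $R$ up.

(ii) Let $[a,b]$ be a gap with $b-a>\delta$, and let $c$ be a lattice point in its interior. At $c$, the chord of $\xi^2/2$ over $[a,b]$ exceeds $c^2/2$ by $(c-a)(b-c)/2$. Since $h''=\mu$, the chord of $h$ exceeds $h(c)$ by at most $\mu(\R)(c-a)(b-c)/(b-a)$. The inequality $g(c)\le\varphi(c)$ therefore gives $b-a\le2\Lambda\mu(\R)$.

(iii) On $(a-\frac\delta2,a+\frac\delta2)$, we have $\Gamma'=\delta^{-2}\Delta_\delta g(a)$. This vanishes if $a$ is not a barrier. Otherwise it lies in $[0,1]$, by \eqref{eq:second}.

(iv) Let $\epsilon:=10^{-4}$, and let $\widetilde\varphi$ be the function $\varphi$ at level $10^4\Lambda$. There is an affine function $\ell$ with $\ell\le\widetilde\varphi$ on $\delta\Z$ and $\ell(a)=\widetilde\varphi(a)$. We have
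$$\varphi(\xi)=(1-\epsilon)\frac{\xi^2}2+\epsilon\widetilde\varphi(\xi).$$
So the convex function $(1-\epsilon)\xi^2/2+\epsilon\ell(\xi)$ lies below $g$, and it touches $g$ at $a$. Hence $\Delta_{2R}g(a)\ge4(1-\epsilon)R^2$. On the other hand, $\Gamma=\gamma$ at the midpoints of the lattice cells. Thus
$$\Delta_{2R}g(a)=4R^2-\delta\sum_\tau\big(\theta(a+\tau)-\theta(a-\tau)\big),$$
where $\tau$ runs over $\frac\delta2,\frac{3\delta}2,\dots,2R-\frac\delta2$. All the summands are nonnegative. The $R/\delta$ summands with $\tau>R$ are at least $\theta(a+R)-\theta(a-R)$. This gives (iv).

(v) We have $\dot h_t(a)=\mathfrak F_t((\cdot-a)_+)$. Subtracting the constant $(-a)_+$ from the multiplier shows that this is $O(1)$, uniformly in $a$ and $t$. Taking the convex envelope does not increase distances in the supremum norm. So $g_t(\xi)$ is Lipschitz in $t$, uniformly in $\xi$.

Fix lattice points $a\le c\le b$ with $a<b$. On the set of times at which $[a,b]$ is a gap,
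$$g_t(c)=\frac{b-c}{b-a}\varphi_t(a)+\frac{c-a}{b-a}\varphi_t(b).$$
Two Lipschitz functions have the same derivative almost everywhere on the set where they agree. There are countably many triples $(a,b,c)$, and $g_t$ is always affine between consecutive lattice points. This proves (v).
\end{proof}

\section{Appendix C: The very high frequencies.}

\begin{proof}[Proof of Lemma \ref{lem:high}]
Here all norms and Fourier multipliers are taken on $\R^d$. Let $P$ be a smooth multiplier at scale $N$, with values in $[0,1]$, equal to $0$ for $|\zeta|\le N/2$ and to $1$ for $|\zeta|\ge N$. Since $V$ is self-adjoint,
$$\|Pu(t)\|_2\le\|Pu_0\|_2+\int_0^t\|[P,V]u\|_2\,dt'.$$
Split $u=u_{\rm lo}+u_{\rm hi}$ at $|\zeta|=N/8$. It suffices to show that $\|[P,V]u\|_2\lesssim N^{-1}\|u_{\rm hi}\|_2$.

The kernel of $1-P$ has first moment $O(1/N)$. By \eqref{eq:hardy},
$$\|[P,V]u_{\rm hi}\|_2\lesssim N^{-1}\|\nabla V\|_\infty\|u_{\rm hi}\|_2\lesssim N^{-1}\|u_{\rm hi}\|_2.$$
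The operator $P$ annihilates $u_{\rm lo}$ and $V(u_{\rm lo},u_{\rm lo})u_{\rm lo}$. Hence $[P,V]u_{\rm lo}=P(V_1u_{\rm lo})$, where
$$V_1:=V(u_{\rm hi},u)+V(u_{\rm lo},u_{\rm hi}).$$
By \eqref{eq:hardy}, $\|V_1\|_\infty\lesssim\|u_{\rm hi}\|_2$. By the Hardy--Littlewood--Sobolev inequality, convolution with $|x|^{-2}$ maps $L^{d/(d-1)}$ to $L^d$. Since $H^1\subset L^{2d/(d-2)}$, we get $\|\nabla V_1\|_d\lesssim\|u_{\rm hi}\|_2$. Therefore
$$\|P(V_1u_{\rm lo})\|_2\lesssim N^{-1}\big(\|\nabla V_1\|_d\|u_{\rm lo}\|_{2d/(d-2)}+\|V_1\|_\infty\|\nabla u_{\rm lo}\|_2\big)\lesssim N^{-1}\|u_{\rm hi}\|_2,$$
which completes the proof.
\end{proof}

\end{document}
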